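\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}

\begin{document}
\title{Bernoulli geodesic flows on every closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every closed connected smooth manifold of dimension at least two carries a $C^\infty$ Riemannian metric whose geodesic flow is Bernoulli, and in particular ergodic, for the Liouville measure. This was known for products of manifolds of dimension at most three and for products of spheres. The positive curvature of our metrics is confined to focusing caps along submanifolds of codimension two. The Pontryagin classes are carried by nonpositively curved pieces, obtained by bending polyhedral billiard tables along their walls.
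\end{abstract}

\section{Introduction}

\subsection{Chaotic geodesic flows and billiards}

In 1963, Arnold~\cite{Ar} proposed to view a dispersing billiard as a flattened surface whose negative curvature is concentrated along the walls. Kourganoff~\cite{Ko} turned this picture into a theorem: under natural hypotheses, a surface flattened onto a dispersing table of finite horizon has an Anosov geodesic flow. Like the embedded surfaces of Donnay and Pugh~\cite{DP}, these examples show that chaos can survive some positive curvature. They remain limited topologically, since a manifold with Anosov geodesic flow has no conjugate points~\cite{Kl} and is therefore aspherical. For the statistical properties of the flow, no such restriction is known.

\begin{question}
Does every closed connected manifold of dimension at least two carry a smooth Riemannian metric with ergodic geodesic flow?
\end{question}

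Donnay~\cite{Do} and Burns and Gerber~\cite{BG1} treated surfaces by means of \emph{focusing caps}. Katok and Burns~\cite{KB} treated all $3$-manifolds, by placing a cap along a hyperbolic knot. Burns and Gerber~\cite{BG2} obtained products of manifolds of dimension at most three. Recently Burns, Gedeon and Ruan~\cite{BGR} obtained all products of spheres; they state the general question in their introduction.\footnote{We recall an announcement on this question by Lohkamp in the 1990s, but know of no published proof.} In this paper we answer it positively.

\subsection{Characteristic classes}

Caps can cross each other safely when the metric is locally a product of surfaces. But such a metric has vanishing Pontryagin forms, so it cannot exist on a K3 surface or on $\mathbb{HP}^2$. We need irreducible pieces of nonpositive curvature in all dimensions. They should be balls, so as to add no topology, and they should have right-angled corners, so that they can be glued. Compact right-angled hyperbolic polytopes exist only up to dimension four. We construct a substitute, containing flats, from the disc bundle of an arbitrary plane bundle. A theorem of Becker~\cite{Be} then reduces all vector bundles to plane bundles.

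\head{Borrowed ideas.} The caps and the use of invariant cones come from the papers quoted above. The metric on the disc bundle follows Anderson~\cite{An}. The slow change of metric in a funnel is a device of Farrell and Jones~\cite{FJ} and Ontaneda~\cite{On}. Convex spacelike hypersurfaces are used as in~\cite{CDM}, truncations as in~\cite{DJS}, and reflections as in~\cite{Da}. The bending of the walls is Arnold's construction, with one new dimension for each wall. In Section~\ref{sDyn} we adapt the classical arguments of Mautner and Hopf.

\section{Main results}

\begin{thm}\label{main}
Every closed connected smooth manifold of dimension at least two carries a $C^\infty$ Riemannian metric whose geodesic flow is Bernoulli for the Liouville measure, with nonzero Lyapunov exponents transverse to the flow almost everywhere.
\end{thm}

The metric depends on a smoothing profile, which is chosen generically at the very end. For $0<s\le1$, let $\Theta_s$ be the Baire space of smooth even functions $\tau\ge0$ of integral $1$ supported in $[-s,s]$, with the $C^\infty$ topology. Those which are positive on $(-s,s)$ form a residual subset $\Theta_s^+$, and $\bigcup_{s'<s}\Theta_{s'}$ is dense in $\Theta_s$.

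All our Riemannian manifolds depend continuously on $\tau\in\Theta_1$. This means that, locally in $\tau$, they can be identified so that the metric varies continuously in the $C^\infty$ topology. Since $\Theta_1$ is convex, their diffeomorphism type does not depend on $\tau$. We write $K(v,w)=\langle R(v,w)w,v\rangle$, without normalization.

\begin{definition}[Scatterers]
Fix a smooth concave function $\psi$ with $\psi(r)=r$ near $0$, $\psi'>0$ on $[0,r_*)$ and $\psi=\pi/2$ on $[r_*,\infty)$. A \emph{cap} is a rescaled copy of the disc $\{r\le r_*\}$ with the metric $dr^2+\sin^2\psi(r)\,d\theta^2$.

Given $\alpha,a>0$, define $f$ by $f(r)=\alpha r/2\pi$ for $r\ge3a$ and $f''(r)=\frac{\alpha}{2\pi a}\tau(\frac ra-2)$. A \emph{scatterer} of angle $\alpha$ is the annulus $\{a\le r<4a\}$ with the metric $dr^2+f^2d\theta^2$, with a cap glued along $r=a$. It can replace a neighborhood of any flat cone point of angle $\alpha$. Its curvature is nonpositive outside the cap. Its \emph{$s$-disc} is the open disc bounded by $r=(2+s)a$.
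\end{definition}

\begin{definition}[Tiles and bricks]
A \emph{tile} is a compact Riemannian manifold with corners such that each face $F$ of codimension $j$ has a neighborhood isometric to $F\times[0,\epsilon)^j$, and each face, including the tile itself, becomes a smooth ball when its corners are rounded.

A \emph{brick} is a tile $P$ with $K\le0$, equipped for each $s$ with finitely many \emph{$s$-tests}. These are maps $\pi$ from open subsets of $\Theta_s\times P$ to manifolds, smooth on $P$ and $C^\infty$-continuous in $\tau$. A pair $v,w\in T_xP$ \emph{passes} if $d\pi(v)$ and $d\pi(w)$ are linearly dependent for every $s$-test defined at $(\tau,x)$. We require that the tests ignore the collar coordinates near the faces, and that:
\begin{itemize}
\item[(B1)] If $\tau\in\Theta_s^+$, every pair with $K(v,w)=0$ passes, except over a closed submanifold of codimension two which is a product in the collars.
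\item[(B2)] If $\tau\in\Theta_{s'}$ with $s'<s$, there is $\delta>0$ with the following property. When $(v,w)$ passes at $x$, the $\delta$-ball about $x$ lies in a Riemannian product of a flat manifold and of factors in each of which the components of $v$ and $w$ are dependent.
\end{itemize}
\end{definition}

\begin{definition}[Tiled manifolds]
A \emph{slab} in a closed Riemannian manifold $A$ is the subset $H\times[0,a]$ of an open set isometric to $H\times(-\epsilon,a+\epsilon)$, with $H$ closed. We denote the last coordinate by $h$. The manifold $A$ is \emph{tiled} if:
\begin{enumerate}
\item it has finitely many slabs, with $\nabla h_i\perp\nabla h_j$ where two of them meet, and the closures of the components of their complement are tiles;
\item it is covered by finitely many charts which are Riemannian products of scatterers, of open subsets of faces of bricks, and of a Euclidean open set. Near a slab, $h_i$ is a Euclidean coordinate. A scatterer which is a factor of one chart is a factor of all the charts that meet its $1$-disc.
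\end{enumerate}
The pattern of charts and the widths of slabs and collars do not depend on $\tau$.
\end{definition}

Rectangular flat tori are tiled, and so are products of tiled manifolds. A \emph{wall} is a cooriented hypersurface which is a disjoint union of components of levels $\{h_i=c\}$, $0<c<a_i$. Walls with no common component are called \emph{transverse}. A \emph{slice} is a union of components of an intersection of pairwise transverse walls. It is tiled by the traces of the slabs which cross it.

\begin{thm}\label{thmCut}
Let $M$ be a closed submanifold with trivial normal bundle in a tiled manifold $A$. Then $M$ is isotopic to a slice, for another metric and tiling of $A$.
\end{thm}

\begin{thm}\label{thmBundle}
Every real vector bundle over a finite connected complex $X$ is stably isomorphic to $f^*TA$, for some tiled manifold $A$ and some map $f:X\to A$.
\end{thm}

\begin{thm}\label{thmDyn}
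The conclusion of Theorem~\ref{main} holds for every connected manifold of dimension at least two which can be tiled.
\end{thm}

Theorem~\ref{main} follows. Choose $f:M\to A$ with $f^*TA$ stably isomorphic to $TM$, and an embedding $\iota:M\to\mathbb T^N$. For large $N$, the embedding $(f,\iota):M\to A\times\mathbb T^N$ has trivial normal bundle. So $M$ can be tiled, and Theorem~\ref{thmDyn} applies.

\head{Structure of the proofs.} In Section~\ref{sCut} we approximate hypersurfaces by staircases, and round their corners with scatterers. The bricks are built in Section~\ref{sPlane}. In Section~\ref{sAll} we pass from plane bundles to all bundles. Section~\ref{sDyn} is independent of these three sections. Its main point is that, for a generic profile, almost no geodesic carries a nonzero perpendicular parallel Jacobi field.

\head{Some questions.} Our metrics are not real analytic, and we do not claim that their ergodicity is stable. Can they be made analytic, as on the $2$-sphere~\cite{BG1}? The metrics of linkages approximate all metrics~\cite{Ko}, but this does not transfer ergodicity. Is every closed connected manifold of dimension at least two a component of the configuration space of a linkage, with ergodic motion?

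\section{Proof of Theorem~\ref{thmCut}}\label{sCut}

We fix $\tau$. All changes of metric take place in the slab coordinates, so the same changes can then be made for every $\tau$.

Given a set $I$ of slabs and levels $c_i\in(0,a_i)$, consider the points with $h_i=c_i$ for $i\in I$ which are interior to no other slab. A component $F$ of this set is called a \emph{fibre}. Moving the $c_i$ to $0$ identifies it with a face of a tile. Thus $A$ is a union of finitely many \emph{pieces} $F\times\sigma$, with $\sigma=\prod_{i\in I}[0,a_i]$. Near a piece, $A$ is a product $U\times\sigma$, where $U$ is a neighborhood of $F$ in its level set. Collapsing the fibres maps $A$ onto a finite complex with cells $\sigma$.

We use two \emph{moves}. The first is to \emph{split} a slab in two by removing a thin subslab from it. The new tiles are products of a face and an interval.

The second is to \emph{resolve} the crossing of two transverse walls $H,H'$. For small $a$, their signed distance functions $h,h'$ identify a neighborhood of $H\cap H'$ with $(H\cap H')\times[-3a,3a]^2$. By splitting, arrange that $\{|h|\le a/2\}$ is a slab and that $\{a/2<|h|<2a\}$ is a gap between slabs, and likewise for $h'$. Remove $(-a,a)^2$ from the square, and glue
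\[(-a,t)\sim(t,-a),\qquad(a,t)\sim(t,a).\]
The result is a square with cone points of angles $3\pi/2$, $3\pi/2$ and $3\pi$, which we replace by small scatterers. The two crossing strips have become two disjoint bent strips. They cut $[-2a,2a]^2$ into two triangles and a hexagon, so the new manifold is tiled, the two thin slabs being merged into one.

We identify the new square with the old one by a diffeomorphism which is the identity near the boundary. We choose it so that the middle line of one bent strip is a convex rounding of the corner of $\{h\le0,h'\le0\}$. For small $a$, any given wall transverse to $H$ and $H'$ meets this region in a product with the square, and remains a wall.

\begin{lemma}\label{round}
Let $D_1,\dots,D_r$ be compact domains bounded by pairwise transverse walls, and let $D=\bigcap D_i$. Let $\nu$ be the set of unit covectors, at points $x\in\partial D$, which are nonnegative combinations of the outward conormals of the $\partial D_i$ through $x$.

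After some moves, there is a domain $D'$ bounded by a wall, which agrees with $D$ outside a given neighborhood of $\partial D$, and whose outward conormals lie in a given neighborhood of $\nu$ up to scale. Finitely many given walls transverse to the $\partial D_i$ remain walls, and are transverse to $\partial D'$.
\end{lemma}
\begin{proof}
Resolve $\partial D_1\cap\partial D_2$, and replace $D_1$ and $D_2$ by their rounded intersection. Its conormals are nonnegative combinations of $dh$ and $dh'$, each of which occurs only within distance $3a$ of its wall. The conormals of the walls through a point are linearly independent. Hence the set $\nu$ of the new family accumulates only on that of the old one as $a\to0$. We conclude by induction on $r$.
\end{proof}

\begin{lemma}\label{normal}
A closed hypersurface $Y_1$ of a tiled manifold is isotopic to one which, near each fibre $F\times\{c\}$, is the product of $U$ and a (possibly empty) hypersurface of $\sigma$.
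\end{lemma}
\begin{proof}
Treat the pieces by increasing dimension of $\sigma$. When we come to $F\times\sigma$, the hypersurface is already a product over $U$ near $\partial\sigma$. Let $o\in F$ be a regular value of the projection $Y_1\cap(U\times\sigma)\to U$. Over a small ball around $o$, the hypersurface is a family of hypersurfaces of $\sigma$, constant near $\partial\sigma$. An isotopy makes it constant over a smaller ball.

Since $F$ is a ball, a compactly supported isotopy of $U$ expands this smaller ball over a neighborhood of $F$. Apply it, and cut it off near $\partial\sigma$, where it preserves $Y_1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thmCut}]
A tubular neighborhood of $M$ contains a chain of two-sided hypersurfaces $M\times S^{k-1}\supset\dots\supset M\times S^0$. It is therefore enough to show that a closed two-sided hypersurface $Y_1$ of a slice $Y$ is isotopic in $Y$ to a slice, after moves which preserve $Y$. Put $Y_1$ in the position of Lemma~\ref{normal}, and let $\varphi$ be the coordinate of a collar of $Y_1$ in $Y$.

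Let $N$ be large. Call a fibre $q\subset Y$ a \emph{node} if its levels $c_i$ are multiples of $a_i/N$, apart from the levels which define $Y$. For $\eta_q\in(\frac12,1)$, the \emph{box} $B_q\subset A$ is obtained by thickening $q$ by $\eta_qa_i/N$ in every slab that contains or touches it. The interiors of the boxes cover $Y$. Each box is a component of an intersection of domains bounded by walls, namely the complements of thin subslabs placed just outside its facets.

Each fibre contained in $Y_1$ has a neighborhood in which $d\varphi(e)>0$ for one of the fields $e=\pm\partial/\partial h_i$, $i\in I$. Choose $0<c'\ll c\ll1$, and then $N$ large. Then every fibre meeting $\{|\varphi|\le c'\}$ lies, with all the boxes a few steps away, in one of these neighborhoods and in $\{|\varphi|<c/2\}$.

Put $\bar\varphi(q)=\max_q\varphi$, and let $\Omega$ be the union of the boxes with $-c\le\bar\varphi(q)\le0$. For large $N$, it contains $\{\varphi=-c'\}$ in its interior and misses $\{\varphi=c'\}$. Choose the $\eta_q$ so that all the walls involved are transverse, and so that
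\[\bar\varphi(q')<\bar\varphi(q)\implies\eta_{q'}>\eta_q.\]

Let $x\in Y\cap\Omega$, with $|\varphi(x)|\le c'$, be interior to none of the boxes of $\Omega$. Then $x$ lies on no facet with outward normal $-e$. Indeed, such a facet of $B_q$ is interior to the box of the node one step behind $q$, and that box is part of $\Omega$. So every nonnegative combination $\xi$ of the outward conormals at $x$ satisfies $\xi(e)\ge0$. In particular it is not a negative multiple of $d\varphi$.

Apply Lemma~\ref{round} to each box, and then to the closures of the complements of the rounded boxes, preserving the walls which define $Y$. We get a rounding of $\Omega$. Its boundary meets $\{|\varphi|\le c'\}\subset Y$ in a slice $Y_1'$, whose outward conormal $\xi$ is nowhere a negative multiple of $d\varphi$.

Both $\xi$ and $d\varphi$ are positive on the sum of their dual unit vectors. Extend this vector field to the collar, keeping $d\varphi$ positive on it. Each orbit from $\varphi=-c'$ to $\varphi=c'$ crosses $Y_1'$ exactly once, transversally. Thus $Y_1'$ is isotopic to $Y_1$.
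\end{proof}

We also need a version for circle bundles. Let $B$ be a closed hypersurface of a ball in a flat torus, tiled as above with rational lengths and levels. Call an object over $B$ \emph{basic} if, near each fibre of $B$, it is the product of $U$ with an object over $\sigma$. Collapsing the fibres is a homotopy equivalence, so every Euclidean plane bundle $E\to B$ may be taken basic. It then defines plane bundles $E_\sigma$ and circle bundles $Z_\sigma$ over the cells $\sigma$.

A \emph{system of metrics} on the $Z_\sigma$ will mean a family of metrics in which, near each face $\sigma'$ of $\sigma$, the metric of $Z_\sigma$ is that of $Z_{\sigma'}$ plus $\sum dh_i^2$.

\begin{lemma}\label{circle}
The $Z_\sigma$ carry a system of metrics obtained by replacing cone points with scatterers in cube complexes. These complexes are locally products of lines, half-lines, and cones made of three or six squares.
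\end{lemma}
\begin{proof}
Let $W\to B$ be the flat $\mathbb T^N$-bundle in which one circle is reflected by the holonomy of $\det E$. It is tiled. The vertical tangent bundle of $Z$ is the pullback of $\det E$. So for large $N$, $Z$ embeds fibrewise in $W$ with trivial normal bundle, and we may take the embedding and the framing basic.

Run the proof of Theorem~\ref{thmCut}. All the moves are basic. In Lemma~\ref{normal}, a fibre has the form $F\times F'$, with $F$ a fibre of $B$, and the hypersurface is already a product along $F$. We make the isotopy in the factor $F'$ only, and cut it off by a product of functions of the collar coordinates of $F$, constant near $F$. This isotopy is basic. We take $\varphi$ basic, and the final vector field can then be taken basic too.

Thus $Z$ gets a basic metric, locally a product of lines and of the scatterers introduced by the moves. Take all lengths and levels rational. Restoring the cone points then gives a cube complex.
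\end{proof}

\section{Proof of Theorem~\ref{thmBundle} for plane bundles}\label{sPlane}

A finite complex is a homotopy retract of the boundary $B$ of its regular neighborhood in a Euclidean space of large dimension, and $TB$ is stably trivial. So it suffices to prove the following, with the notation of Lemma~\ref{circle}.

\begin{prop}\label{plane}
A neighborhood of the zero section of $E$ is diffeomorphic to an open subset of a tiled manifold.
\end{prop}

We will build a brick $P_\sigma$ in each $E_\sigma$. Its facets over the facets of $\sigma$ are called \emph{sides}. Each step is carried out for all $\sigma$ at once, and restricts on a side to the same step for that side.

For symmetric bilinear forms, put
\[(S\wedge T)(v,w)=\tfrac12\big(S(v,v)T(w,w)+S(w,w)T(v,v)\big)-S(v,w)T(v,w).\]
This is nonnegative when $S,T\ge0$. Until the last step, the sides will be defined by functions $u_i\ge0$ which satisfy, near the sides,
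\begin{equation}\label{star}
\Hess u_i=x_iS,\qquad\langle\nabla u_i,\nabla u_j\rangle=\delta_{ij}+c\,x_ix_j,\qquad K\le-C^{-1}S\wedge S.
\end{equation}
Here $C$ is a constant, $S\ge0$ is a symmetric form, and $c\ge0$ and $0\le x_i\le Cu_i$ are functions.

The first two identities hold for every warped metric $g'+\phi^2\sum dx_i^2$, with $g'$ and $\phi$ independent of the $x_i$. One takes $u_i=\phi x_i$, $S=\Hess\phi$ and $c=|\nabla\phi|^2$.

\head{The core.}
\begin{lemma}\label{core}
Let $k_1$ be a smooth system of metrics on the $Z_\sigma$. Then $E_\sigma$ has a metric of negative curvature off the zero section, satisfying~\eqref{star}, whose end is $(dz^2+k_1)/z^2$ with $z$ small.
\end{lemma}
\begin{proof}
Choose a basic connection $\omega$ on $E$. For large $\lambda$, consider
\[d\rho^2+\sinh^2\rho\;\omega^2+\phi^2\textstyle\sum dh_i^2,\qquad\phi=\lambda\cosh\rho.\]
Split $v\wedge w=b_{hh}+b_{hv}+b_{vv}$ into horizontal, mixed and vertical parts. For a flat connection,
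\[K(v,w)=-\tanh^2\rho\,|b_{hh}|^2-|b_{hv}|^2-|b_{vv}|^2.\]
In general, for bounded $\rho$, the curvature tensor differs from this one by $o(1)$ as $\lambda\to\infty$, together with its derivatives.

The zero section is flat, and it is the fixed set of the isometry $-1$. By parity, the error is $o(1)\rho^2$ in the block $(hh,hh)$ and $o(1)\rho$ in the block $(hh,hv)$. For the block $(hh,vv)$, the identity $(v\wedge w)\wedge(v\wedge w)=0$ gives $|b_{hh}||b_{vv}|\le C|b_{hv}|^2$. Hence $K$ is at most half of the displayed expression. Moreover $\Hess\phi=\phi\,(g_{\rm vert}+\tanh^2\rho\;g_{\rm hor})$, which gives~\eqref{star}.

For large $\rho$ the curvature is close to $-1$, uniformly in $\lambda$, and the metric is asymptotic to $d\rho^2+e^{2\rho}k_0$ for some $k_0$. Pass to this metric by a cutoff. Continue with $d\rho^2+e^{2\rho}k(\rho)$, where $k(\rho)$ moves very slowly along the segment from $k_0$ to $\lambda^2k_1/4$. The curvature stays close to $-1$. Near the sides the metric stays warped, with $\Hess\phi$ close to $\phi g$. Finally, take $z$ proportional to $e^{-\rho}$.
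\end{proof}

\head{Almost flat cells.} Call a convex polygon \emph{centered} if it is inscribed in a circle whose center is interior to the polygon.

\begin{lemma}\label{cells}
There is a compact family of centered polygons with the following property. For each $\eta>0$ there is a smooth system $k_1$ such that, for all large integers $N$ in an arithmetic progression, the $Z_\sigma$ have polyhedral metrics, products near the faces, for which:
\begin{enumerate}
\item each cell is a product of polygons of the family, of their edges, and of unit segments;
\item the metric is locally a product of lines, half-lines and cones of angles $2\pi+O(1/N)$;
\item after the cones are smoothed in discs of a fixed radius, the metric is $\eta$-close to $N^2k_1$ in the $C^2$ norm of $N^2k_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiply the lengths in Lemma~\ref{circle} by $N$, and subdivide into unit cubes. It suffices to modify each two-dimensional factor near its cone point, which is made of $m\in\{3,6\}$ quadrants.

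The vertices at $\ell^\infty$-distance $j$ from the apex form a ring. Give all the edges of this ring the length $a_j=a(j/N)$, and keep the other edges of length $1$. Here $a$ is smooth and monotone, equal to $\tan(\pi/m)$ near $0$ and to $1$ outside a small neighborhood of $0$. The squares on the diagonals of the quadrants become kites with sides $1,1,a_j,a_j$ and two opposite right angles. The other squares become isosceles trapezoids close to rectangles. All of these are centered.

The angle at the apex is $2m\arctan a_1=2\pi$. At any other vertex it is $2\pi+O(1/N)$, because $a_{j+1}-a_j=O(1/N)$.

Rescaled by $1/N$, these surfaces converge in the bi-Lipschitz sense to $m$ sectors $\{|x|\le y\}$ with the metric $dy^2+a(y)^2dx^2$, glued along their sides. This is a continuous Riemannian metric, flat near the apex and unchanged far from it. Approximate it uniformly by a smooth metric, which defines $k_1$.

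Before rescaling, we now have two smooth surfaces which are almost Euclidean on unit balls, and a map between them with bi-Lipschitz constant close to $1$. On each unit ball this map is uniformly close to an isometry. Mollifying it at a fixed scale gives a diffeomorphism, the identity outside the modified region, which yields (3).
\end{proof}

\head{A polyhedral table.} Fix $R$ larger than twice the circumradii of the cells. Over the polyhedral $Z_\sigma$, consider the hyperbolic cone metric $(dz^2+g_Z)/z^2$. Let $\Pi$ be the region lying above the hemispheres of radius $R$ centered at the vertices. Since the cells are centered, the Voronoi cell dual to a cell $D$ lies in the open star of $D$ and meets $D$ at its circumcenter. It is covered by a face $F_D$ of $\Pi$. A face $F_D$ meets a side, or a singular stratum, only if $D$ is contained in it.

We regard $\Pi$ as the level $r=1$ in the Lorentz cone $\Lambda$ with metric $-dr^2+r^2(dz^2+g_Z)/z^2$. In a Euclidean chart $x$ of $Z_\sigma$, the components of $X=\frac rz(x,1,|x|^2+z^2)$ are linear coordinates of Minkowski space, and $\langle X,X\rangle=-r^2$. The sides are defined by the linear functions $u_i=rx_i/z$. The hemisphere at the vertex $p$ has an inward unit normal $\nu_p$, and
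\[\langle\nu_p,\nu_q\rangle=1-|p-q|^2/2R^2.\]

Write the circumcenter of $D$ as a strictly positive convex combination $\sum\lambda_pp$ of its vertices. Put $n_D=\sum\lambda_p\nu_p$, and let $R_D$ be the circumradius. Then $\langle n_D,\nu_p\rangle=1-R_D^2/R^2$ for every vertex $p$ of $D$. Hence
\begin{equation}\label{gram}
\langle n_D,n_{D'}\rangle=t_D:=1-R_D^2/R^2>0\qquad\text{for }D'\subseteq D.
\end{equation}
The span $V_D$ of the $\nu_p$, $p\in D$, is spacelike. Near $F_D$ we have an orthogonal product $\Lambda=\Lambda_D\times V_D$, and we write $X=X_D+Y_D$ accordingly. The factor $\Lambda_D$ is the product of a time axis and of the cone normal to $D$ in $Z_\sigma$. It contains the singular factors and the coordinates $u_i$.

Now smooth each singular factor $d\rho^2+(\alpha/2\pi)^2\rho^2d\theta^2$ of $\Lambda$, by changing the coefficient $\alpha/2\pi$ to $1$ near $\rho=0$. We do so within a small fixed radius, so that only the faces $F_D$ which meet the stratum are affected. This creates curvature $O(1/N)$ in that factor, and changes the Hessian of $\rho^2$ by $O(1/N)$.

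On $\{r=1\}$, the radius of smoothing measured in $Z_\sigma$ is proportional to $z$. Make it constant for $z\ge3R$. For $4R\le z\le5R$, interpolate between the smoothed metric and $N^2k_1$. Choose $\eta$ small and then $N$ large. The curvature is then close to $-1$, and the region $z\ge5R$ can be replaced by the core given by Lemma~\ref{core}. Property~\eqref{star} holds throughout. From now on, $\Pi$ denotes the resulting compact manifold with corners.

\head{Flattening near the faces.} Let $m$ be the largest dimension of a cell. Choose constants, each small enough with respect to the previous ones,
\[1\gg\epsilon_m\gg\dots\gg\epsilon_0\gg\theta\gg e_m\gg\dots\gg e_1\gg\beta>e_0=0.\]
Write $\epsilon_D$ and $e_D$ for the constants of index $\dim D$. Near $F_D$, put
\[q_D=\langle X_D,X_D\rangle+\epsilon_D=-r^2-|Y_D|^2+\epsilon_D.\]
We include the empty cell, with $V_\emptyset=0$ and $q_\emptyset=-r^2$. Consider the regularized maximum
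\[q=\int\max_D(q_D+\theta s_D)\prod_D\tau(s_D)\,ds_D,\]
and replace $\{r=1\}$ by the radial graph $\Sigma=\{q=-1\}$ over $\Pi$. This changes nothing away from the faces.

Call $D$ \emph{$s$-active} at a point if $q_D>\max_{D'}q_{D'}-2s\theta$. The function $q$ is convex in the $q_D$, and the weights $w_D=\partial q/\partial q_D$ are nonnegative with sum $1$. For $\tau\in\Theta_s$, only $s$-active cells have positive weight. For $\tau\in\Theta_s^+$, all of them do.

\begin{lemma}\label{flat}
The $1$-active cells at a point form a chain. Where $|Y_D|^2<\theta$, they all contain $D$, so that $\Sigma$ is locally a product $\Sigma_D\times V_D$ there.

The second fundamental form $S$ of $\Sigma$ near the faces is nonnegative, and its kernel lies in $V_D$ whenever $w_D>0$. Moreover $K\le-\frac12S\wedge S$, and~\eqref{star} holds.
\end{lemma}
\begin{proof}
Let $D'$ be $1$-active. Comparison with $q_\emptyset$ gives $|Y_{D'}|^2\le\epsilon_{D'}+2\theta$. Suppose that $D\not\subseteq D'$ and $|Y_D|^2\le\epsilon_{D'}+2\theta$. The point is close to both faces, so they meet in a face $F_{D''}$, with $D''\supsetneq D'$ and $|Y_{D''}|^2\le C(\epsilon_{D'}+\theta)$. Then $q_{D''}>q_{D'}+2\theta$, a contradiction. This proves the first two statements.

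Let $D_1$ be the largest $1$-active cell. Write a tangent vector of $\Sigma$ as $\xi+\zeta$, with $\xi$ tangent to $\Lambda_{D_1}$ and $\zeta\in V_{D_1}$. Put $L=\sum w_D|\zeta_D|^2$, where $\zeta_D$ is the component of $\zeta$ orthogonal to $V_D$. Let $\|\xi\|$ be the Euclidean norm obtained by reversing the sign of the metric along $X_{D_1}$. By convexity of $q$,
\[\tfrac12\Hess q(\xi+\zeta,\xi+\zeta)\ge\langle\xi,\xi\rangle+L-O(1/N)\|\xi\|^2.\]
The tangency condition and the Cauchy--Schwarz inequality give $\langle X_{D_1},\xi\rangle^2\le|Y_{D_1}|^2L$, and $|Y_{D_1}|$ is small. Hence $S\ge\frac14(\|\xi\|^2+L)$.

The Gauss equation for a spacelike hypersurface reads $K=K_\Lambda-S\wedge S$. The term $K_\Lambda$ is $O(1/N)$ and involves only the factor $\Lambda_{D_1}$, so $K\le-\frac12S\wedge S$. Finally, the $u_i$ are linear with orthonormal gradients. So~\eqref{star} holds with $c=1$, where $x_i$ is the derivative of $u_i$ along the unit normal of $\Sigma$.
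\end{proof}

\head{Truncating and bending.} For each nonempty cell, put $u_D=\langle X,n_D\rangle-e_D$ near $F_D$. Keep the part of $\Sigma$ where all the $u_D$ are nonnegative. If $u_D\le3\beta$ at one of its points, then $|Y_D|\le C(e_D+\beta)$, because the $\lambda_p$ are positive. Two cells with this property are comparable: otherwise the cell $D''$ which they span would have $u_{D''}<0$.

So these cells form a chain, and $\Sigma=\Sigma_D\times V_D$ near the point, where $D$ is the largest of them. The functions $u_i$ live on the first factor. The functions $u_{D'}$ of the chain are affine on the second, and by~\eqref{gram} their Gram matrix is $\big(\min(t_{D'},t_{D''})\big)$. As the $t_{D'}$ are distinct, this matrix is invertible, and its inverse is tridiagonal with negative entries next to the diagonal.

Let $\vartheta(y)$ decrease from $\pi/2$ to $0$, with $\vartheta'(y)=-\frac\pi{2\beta}\tau(y/\beta)$. Put $u(y)=\int_{-\infty}^y\cos\vartheta$. For each index $a$, of a side or of a cell, add a coordinate $y_a\ge-2\beta$ near $\{u_a=0\}$. Define
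\[P_\sigma=\{(x,(y_a)):u_a(x)=u(y_a)\},\qquad g_P=g_\Sigma+\sum_a\sin^2\vartheta(y_a)\,dy_a^2.\]
The region $\{y_a\le-\beta\}$ is a product collar, and these collars are orthogonal.

\begin{lemma}
$P_\sigma$ is a brick.
\end{lemma}
\begin{proof}
\emph{The faces.} The field $\partial_z$ is transverse to the facets $\{u_D=0\}$ and tangent to the sides. So $P_\sigma$ and the intersections of its sides are disc bundles over cells, hence balls. Any other face corresponds to a chain, with largest cell $D$. It is the product of a convex polytope in $V_D$ and of a region of $\Sigma_D$. This region is a graph over a subset of the normal cone of $D$ which is star-shaped about the apex, with outer boundary transverse to the rays. So all faces are balls.

\emph{The curvature.} By continuity and the product structure of the collars, it suffices to compute on a face, where some of the $u_a$ vanish identically, at a point where $\vartheta(y_a)<\pi/2$ for the others. There $P_\sigma$ is the graph of the functions $b_a=b(u_a)$, with $b'=-\tan\vartheta\le0$ and $b''\ge0$. By the Gauss equation, taking the graph adds to $K$ the term
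\[\sum_{a,a'}G^{aa'}\Hess b_a\wedge\Hess b_{a'},\qquad G_{aa'}=\delta_{aa'}+\langle\nabla b_a,\nabla b_{a'}\rangle.\]

For the sides, insert~\eqref{star}. Then $G$ is a diagonal matrix plus a matrix of rank at most one, and the added term equals
\[\frac{\mu\,S\wedge S-2\,T\wedge S-c\,T\wedge T}{1+c\mu},\quad\text{where}\quad\mu=\sum\frac{b_i'^2x_i^2}{1+b_i'^2},\quad T=\sum\frac{|b_i'|\,b_i''x_i}{1+b_i'^2}\,du_i^2\ge0.\]
Since $\mu=O(\beta^2)$, the new $K$ is at most half of the old one.

In the factor $V_D$, the cells with $u_a\equiv0$ divide the rest of the chain into \emph{groups}. On the face, the inverse Gram matrix of the remaining $u_a$ is a principal submatrix of the tridiagonal matrix above. So different groups span orthogonal factors.

Within a group, keep the indices with $b_a'\ne0$. Let $\Gamma$ be their Gram matrix, and let $\Delta=\operatorname{diag}|b_a'|$. Then
\[G^{-1}=I-\Delta(\Gamma^{-1}+\Delta^2)^{-1}\Delta.\]
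The matrix $\Gamma^{-1}+\Delta^2$ is positive definite and tridiagonal, with negative entries next to the diagonal. Its inverse therefore has positive entries, and $G^{aa'}<0$ for $a\ne a'$. The curvature of this factor is
\begin{equation}\label{group}
K=\sum_{a<a'}G^{aa'}b_a''b_{a'}''\,(du_a\wedge du_{a'})^2\le0.
\end{equation}

\emph{The tests.} Given $s$, call an index \emph{vertical} if $y_a\le-s\beta$, and \emph{bent} if $|y_a|<s\beta$. We use two kinds of tests:
\begin{enumerate}
\item the map $(X_D,(y_i)_{i\in J})$, on the open set where $D$ is $s$-active and the sides in $J$ are not vertical (in the core, $X_\emptyset$ means the point of $\Sigma$);
\item the map $(y_D,y_{D'})$, on the open set where $D\subsetneq D'$ are bent and no cell between them is vertical.
\end{enumerate}
For $\tau\in\Theta_s^+$, active cells have positive weight and bent indices have $b''>0$. So (B1) follows from Lemmas~\ref{core} and~\ref{flat} and from~\eqref{group}. The exceptional submanifold is the zero section.

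Now let $\tau\in\Theta_{s'}$ with $s'<s$. On a ball of uniform radius about $x$, only the cells which are $s$-active at $x$ have positive weight, and $\vartheta(y_a)$ is constant unless $a$ is bent at $x$. Let $D$ be the smallest $s$-active cell. The ball lies in the product of the bent $\Sigma_D$, of one factor for each group of bent cells, and of a flat factor. A test of the first kind is an immersion on the first factor, and the $y_a$ are coordinates on the factors of the groups. This gives (B2).
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{plane}]
Extend the collars to $y_a\ge-3\beta$. The side of $P_\sigma$ over $\sigma'$ is $P_{\sigma'}$, so we may replace each piece $F\times\sigma$ of $B$ by $F\times P_\sigma$. We get a manifold with corners which contains a neighborhood of the zero section of $E$.

Color its facets $\{y_D=-3\beta\}$ by $\dim D$. Distinct facets of the same color are disjoint. Take copies indexed by $(\mathbb Z/2)^{m+1}$, and glue two copies along the facets of color $j$ when their indices differ only in place $j$. The resulting closed manifold is tiled, with slabs formed by the regions $\{y_a\le-2\beta\}$.
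\end{proof}

\section{End of the proof of Theorem~\ref{thmBundle}}\label{sAll}

Let $G_k=O(2)^k\rtimes\mathfrak S_k\subset O(2k)$, and let $G=\bigcup G_k$. We use the following result.

\begin{fact}[Becker~\cite{Be}]\label{becker}
Every map from a finite connected complex to $BO$ lifts, up to homotopy, along the map $BG^+\to BO$ induced by $G\subset O$. Here $BG^+$ is Quillen's plus construction for the commutator subgroup of $\pi_1BG$.
\end{fact}

Becker's formulation is that the infinite loop map $\Omega^\infty\Sigma^\infty BO(2)\to BO$ has a homotopy section. The form above follows from the group completion theorem, which identifies $BG^+$ with a component of $\Omega^\infty\Sigma^\infty(BO(2)_+)$~\cite{Se,MS}.

\begin{lemma}\label{wreath}
Theorem~\ref{thmBundle} holds for bundles with structure group $G_k$.
\end{lemma}
\begin{proof}
Such a bundle $\xi$ is given by an $\mathfrak S_k$-covering $\tilde X\to X$ and an equivariant map $\tilde X\to\mathrm{Gr}^k$, where $\mathrm{Gr}$ is a finite Grassmannian of planes. Proposition~\ref{plane} gives a map from $\mathrm{Gr}$ to a tiled manifold $A_0$ which pulls $TA_0$ back to the tautological bundle plus $\R^d$. We can increase $d$ at will by multiplying $A_0$ by a torus.

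As before, $X$ is a homotopy retract of a tiled hypersurface $B$. Let $\tilde B$ be the induced covering, and put $A=(\tilde B\times A_0^k)/\mathfrak S_k$. The natural map $X\to A$ pulls $TA$ back, stably, to $\xi$ plus $d$ copies of the permutation bundle. The latter has finite holonomy, so its rational Pontryagin classes vanish and it has finite order in $\widetilde{KO}(X)$. Take $d$ divisible by this order.

The manifold $A$ is tiled, except for one point: a slab coming from $A_0^k$ may cross itself, because of the monodromy. We call these slabs \emph{vertical}, and we cut them up. By Lemma~\ref{round} applied to boxes, we may assume that $B$ is covered by the interiors of domains $D_1,\dots,D_r$, bounded by transverse walls, near each of which the covering is trivial. Treat the $D_j$ in turn.

Split each vertical slab into four thin parallel slabs, grouped in two consecutive pairs. Over a collar of $\partial D_j$, each connected component of a pair is embedded. Assign to it its own parallel copy $H$ of $\partial D_j$, and open a gap around $H$ by splitting. Near the crossing, the manifold is the product of a closed manifold and a rectangle, in which the pair forms two parallel strips. Replace them by two U-shaped strips, one on each side of $H$.

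Change the metric inside the rectangle so that these strips have flat product neighborhoods. Fill the rest with Euclidean triangles, and replace the cone points by scatterers. A new tile is either the product of a face and a bigon, or an old tile to which collars with two notches have been attached along some facets. So all faces are still balls.

After this, no connected vertical slab passes through the collar of $\partial D_j$. At the end, each connected vertical slab lies over a neighborhood of a single $D_j$, and is therefore embedded.
\end{proof}

\begin{lemma}\label{surgery}
Let $\gamma$ be an embedded circle with trivial normal bundle in a tiled manifold. Some surgery along $\gamma$ yields a tiled manifold.
\end{lemma}
\begin{proof}
By Theorem~\ref{thmCut} we may assume that $\gamma$ is a slice. It then has a neighborhood isometric to the product of $\gamma$ and a cube. Lemma~\ref{round} rounds this to a domain $\gamma\times D$ bounded by a wall, with $D$ a ball. Replace this domain by $D^2\times\partial D$, keeping the slab around its boundary.

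The slabs of the form $\gamma\times(\text{slab of }\partial D)$ extend as products. Split each of the other slabs crossing the boundary in two, and join the two halves by U-shaped strips in $D^2$, close to $\partial D^2$. Choose the metric on $D^2$ as in the previous proof.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thmBundle}]
Let $\Xi$ be the Poincar\'e homology sphere minus a ball. It is acyclic, and $\pi_1\Xi$ maps onto $\mathfrak A_5\subset\mathfrak S_5$. The normal closure of $\mathfrak A_5$ in $\pi_1BG$ is the commutator subgroup. So $BG^+$ is the mapping cone of $\Xi\to BG$.

By Fact~\ref{becker} and compactness, the given bundle is stably a pullback of a class $\xi$ on $X_0\cup C\Xi$, where $X_0$ is a finite connected subcomplex of some $BG_k$. Lemma~\ref{wreath} gives $f:X_0\to A$ with $f^*TA=\xi|_{X_0}$ stably. We may assume that $\dim A$ is large.

The image of $\pi_1\Xi$ in $\pi_1A$ is perfect, so it consists of orientation-preserving loops. Kill its generators by Lemma~\ref{surgery}, along circles which miss $f(X_0)$. This does not change $f^*TA$. The map $\Xi\to A$ is now trivial on $\pi_1$. As $\Xi$ is acyclic, it is null-homotopic, and $f$ extends to $X_0\cup C\Xi$. Finally, the restriction $KO(X_0\cup C\Xi)\to KO(X_0)$ is an isomorphism, so $f^*TA=\xi$ stably.
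\end{proof}

\section{Proof of Theorem~\ref{thmDyn}}\label{sDyn}

Let $M$ be a connected tiled manifold of dimension $n\ge2$. At a vertex of a tile, $n$ slabs cross in a flat box with coordinates $h_1,\dots,h_n$. Choose small distinct numbers $c_1,\dots,c_{n-1}>0$. Along each submanifold $\{h_i=h_{i+1}=c_i\}$, insert a very small scatterer of angle $2\pi$. We call these scatterers \emph{marked}. Two of them which share a slab are disjoint, so the metric is still locally a product of scatterers, faces of bricks and lines.

We denote the geodesic flow on $TM\setminus0$ by $\Phi_t$, and the Liouville measure by $\mu$. Tangent vectors to $TM$ are written $(J,J')$, as initial conditions of Jacobi fields, and $\omega$ is the symplectic form. A quadratic form on a symplectic space is a \emph{sector form} if it equals $\omega(\xi_1,\xi_2)$, where $\xi=\xi_1+\xi_2$ is the decomposition along two transverse Lagrangian subspaces. The basic example is $\langle J,J'\rangle$. We use two classical results.

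\begin{fact}[Wojtkowski~\cite{Wo}]\label{woj}
Consider a bounded symplectic cocycle over a flow preserving a finite measure. Suppose that a measurable field of sector forms $Q$ is nondecreasing. Suppose also that it is \emph{eventually strict}: at almost every point there is a time after which $Q$ has strictly increased on all nonzero vectors. Then all Lyapunov exponents are nonzero almost everywhere.
\end{fact}

\begin{fact}[Katok and Burns~\cite{KB}]\label{kb}
Consider a smooth contact flow on a closed manifold, and a connected invariant open set $\mathcal U$. Suppose that the contact distribution over $\mathcal U$ carries a continuous field of sector forms which is nondecreasing and eventually strict. Then the flow on $\mathcal U$ is Bernoulli for the contact volume.
\end{fact}

\head{An invariant cone field.}
\begin{lemma}\label{cap}
A nonconstant geodesic which meets the interior of a cap crosses it in finite time. Between entry and exit, its normal Jacobi fields are transformed by $(j,j')\mapsto-(j+Tj',j')$, where $T\ge0$ depends continuously on the geodesic.
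\end{lemma}
\begin{proof}
Take the unit cap and a geodesic of unit speed. Its Clairaut constant satisfies $|c|<1$, which gives the first statement. The Killing field $\partial_\theta$ is parallel along the boundary, and its normal component has opposite values at entry and exit. So $(1,0)\mapsto(-1,0)$.

Varying the angle of entry gives $T=(1-c^2)\Delta'(c)$, where $\Delta(c)$ is the total variation of $\theta$. For $c>0$, the substitution $\cot\psi=c^{-1}\sqrt{1-c^2}\,\cos t$ in Clairaut's integral yields
\[\Delta(c)=\int_{-\pi/2}^{\pi/2}\frac{dt}{\psi'}.\]
For fixed $t$, the value of $\psi$ increases with $c$, and so does $1/\psi'$ by concavity. Thus $\Delta'\ge0$. The case $c\le0$ follows by symmetry and continuity.
\end{proof}

Let $\mathcal U$ be the set of vectors whose component in each closed cap containing their foot point is nonzero, and is not tangent to the boundary of that cap. It is open and invariant. Its complement has codimension at least two, so $\mathcal U$ is connected and has full measure.

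On $\mathcal U$, define $Q$ from $\langle J,J'\rangle$ as follows. For each cap containing the foot point, replace the term $jj'$ of the normal component in that cap by
\[(j_0+\lambda Tj_0')\,j_0'.\]
Here $(j_0,j_0')$ is the value at the entry, and $\lambda\in[0,1]$ is the fraction of the crossing which has elapsed.

By Lemma~\ref{cap}, $Q$ is continuous, and each factor contributes a nondecreasing term. Outside the caps, the derivative of this term is $|J'|^2-K(\dot\gamma,J)$, computed in the factor. The form $Q$ is a sector form, and so is its restriction to the contact distribution.

Let $\mathcal N(v)$ be the space of initial values of the parallel Jacobi fields along the geodesic of $v$. It contains $v$. A geodesic which crosses a cap also crosses the negative curvature of the same scatterer. There, if $Q$ is constant or $J$ is parallel, the normal component of $J$ in that factor must vanish. We deduce:

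\begin{fact}\label{neutral}
Along an orbit in $\mathcal U$, $Q$ is constant on a Jacobi field if and only if this field is parallel.
\end{fact}

The vectors on which $Q$ is constant during $[-t,t]$ form a subspace, which decreases with $t$ and so stabilizes. By Poincar\'e recurrence, $Q$ is therefore eventually strict on the contact distribution as soon as $\dim\mathcal N=1$ almost everywhere. By Facts~\ref{woj} and~\ref{kb}, it remains to find one $\tau$ with this property.

\head{Parallel Jacobi fields.} The $s$-tests of $M$ are those of its brick factors, together with the projections onto the $s$-discs of its scatterers. For $\tau\in\Theta_s$, let $\mathcal N_s(v)$ be the space of vectors $w$ whose parallel transport is such that $(\dot\gamma(t),w(t))$ passes for all $t$. Since the tests have open domains, $\dim\mathcal N_s$ is upper semicontinuous in $(\tau,v)$.

If $\tau\in\Theta_s^+$, then $\mathcal N\subseteq\mathcal N_s$ almost everywhere. This follows from (B1), and from the fact that almost every geodesic meets negative curvature at each passage through an $s$-disc.

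If $\tau\in\Theta_{s'}$ with $s'<s$, then (B2) holds on $M$. So $\mathcal N_s\subseteq\mathcal N$. Moreover, for a unit vector $w\in\mathcal N_s(v)$, the map $(t,a)\mapsto\exp(a\,w(t))$, $|a|<\delta$, is totally geodesic. We call it the \emph{flat strip} of $w$.

\begin{prop}\label{null}
Let $s'<s$, $\tau\in\Theta_{s'}$ and $k\ge2$. If $\dim\mathcal N\le k$ almost everywhere, then $\dim\mathcal N_s<k$ almost everywhere.
\end{prop}
\begin{proof}
Suppose that the invariant cone $\mathcal A=\{v\in\mathcal U:\dim\mathcal N_s=\dim\mathcal N=k\}$ has positive measure. Let $\mathcal K$ be the support of $\mu|_{\mathcal A}$. It is a closed invariant cone, on which $\dim\mathcal N_s\ge k$.

\emph{Step 1: shifts.} Let $\mathcal S_wv$ be the parallel transport of $v$ along $a\mapsto\exp(aw)$, $0\le a\le1$. Let $\mathcal B(v)$ be the ball of radius $\delta/2$ in $\mathcal N(v)$. We claim that
\[e(v)=\max_{w\in\mathcal B(v)}\operatorname{dist}(\mathcal S_wv,\mathcal K)\]
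vanishes almost everywhere on $\mathcal A$. We work in the set $\{1\le|v|\le2\}$.

The space $\mathcal N_s(v)$ is defined by finitely many of its linear conditions, and these persist near $v$. So $\mathcal N|_{\mathcal A}$ is locally the restriction of a smooth bundle. If $w$ is a smooth section of this bundle, the maps $v\mapsto v+\epsilon w(v)$ tend to the identity in the $C^1$ topology. Hence they send $\mathcal A$ into $\mathcal K$, except for a set whose measure tends to $0$.

Let $e_\epsilon(v)$ be the Hausdorff distance between $\mathcal B(v)$ and $\{w\in\mathcal B(v):v+\epsilon w\in\mathcal K\}$. Using finite nets of sections, we see that $e_\epsilon\to0$ in measure.

Until time $1/\epsilon$, the geodesic of $v+\epsilon w$ runs in the flat strip of $w$. So $\Phi_{1/\epsilon}(v+\epsilon w)$ is within $O(\epsilon)$ of $\mathcal S_{w(1/\epsilon)}\Phi_{1/\epsilon}v$. Since $\mathcal K$ is invariant,
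\[e(\Phi_{1/\epsilon}v)\le C\big(e_\epsilon(v)+\epsilon\big).\]
As $\Phi_t$ preserves $\mu$, the claim follows.

\emph{Step 2: unstable manifolds.} Over $\mathcal A$, the bundles $\mathcal N\oplus\mathcal N$ and $\mathcal N^\perp\oplus\mathcal N^\perp$ are invariant and symplectic. The first has zero exponents. On the second, $Q$ is a sector form, and it is eventually strict by Fact~\ref{neutral}. By Fact~\ref{woj}, the unstable space $E^u\subset\mathcal N^\perp\oplus\mathcal N^\perp$ has dimension $n-k$. Monotonicity gives $Q>0$ on $E^u\setminus0$. Therefore
\[L(v)=E^u(v)\oplus\big(\mathcal N(v)\oplus0\big)\]
is a Lagrangian subspace on which $Q\ge0$, and this sum is orthogonal.

Call $v\in\mathcal A\cap\mathcal K$ \emph{typical} if this holds, if $e(v)=0$, and if $v$ has an unstable manifold $W(v)$ in the sense of Pesin. By absolute continuity and the Hopf argument~\cite{PS}, for almost every $v\in\mathcal A$, almost every point of $W(v)$ is typical. In particular $W(v)\subset\mathcal K$, and $Q\ge0$ on its tangent spaces.

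For almost every $v$, a path in $W(v)$ of finite $Q$-length $\int\sqrt Q$ stays in a compact subset of $W(v)$. Indeed, by recurrence there are $t_j\to\infty$ such that the local unstable discs at $\Phi_{-t_j}v$ have a fixed radius, with $Q$ uniformly positive on them. Under $\Phi_{-t_j}$, any given point of the path approaches the center of the disc. If the path leaves every compact set, its image must reach the boundary of the disc. Since $Q$ is nondecreasing, every tail of the path then has $Q$-length at least some fixed positive constant, so the total is infinite.

\emph{Step 3: exterior normals.} Let $f$ be a smooth function whose restriction to $\mathcal K$ has a local minimum at $v_0\in\mathcal U$. Let $\xi$ be its symplectic gradient. We claim that $Q(\xi)=0$ at $v_0$.

Suppose that $Q(\xi)<0$. The form $df$ vanishes on a Lagrangian subspace $L$ only if $\xi\in L$. By compactness, there is $c>0$ such that, near $v_0$, $\|df|_L\|\ge3c$ for every Lagrangian $L$ on which $Q\ge0$.

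Take points $v_j\to v_0$ as in Step 2. In $W(v_j)$, follow the steepest descent of $f$ as long as its slope is at least $c$. Since $f\ge f(v_0)$ on $\mathcal K$ near $v_0$, this path has length at most $(f(v_j)-f(v_0))/c$, which tends to $0$. By Step 2, it ends at a point of $W(v_j)$.

Close to this point we find a typical $v_j'$ with $\|df|_{E^u}\|\le2c$, and hence $\|df|_{\mathcal N\oplus0}\|\ge c$. By Step 1, a shift of small fixed size from $v_j'$ stays in $\mathcal K$ and lowers $f$ by a fixed amount. Since $v_j'\to v_0$, this contradicts minimality. Reversing time excludes $Q(\xi)>0$ in the same way.

\emph{Step 4: holonomy.} Apply Step 3 to all the functions $f\circ\Phi_{-t}$. It shows that $Q$ vanishes along the whole orbit of $\xi$. By Fact~\ref{neutral}, $\xi=(J,0)$, so $df$ vanishes at $v_0$ on all horizontal vectors.

By Bony's theorem~\cite{Bo}, a closed set is invariant under every Lipschitz vector field annihilated by all such covectors $df$. Hence $\mathcal K\cap\mathcal U$ is invariant under parallel transport within $\mathcal U$.

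Take a vector of $\mathcal K\cap\mathcal U$. Moving each of its cap components along its own geodesic brings it outside all the caps. The complement of the caps is connected, so we may go on to the flat box. Small loops in the marked scatterers give rotations of the planes $(h_i,h_{i+1})$, and these generate $SO(n)$. Thus $\mathcal K$ contains every nonzero vector over the flat part of the box.

Now consider a straight segment in the box with direction $(1,\dots,1)$. The differences $h_i-h_{i+1}$ are constant along it, and can be prescribed. Choose them so that the segment meets the $s$-disc of each marked scatterer, but misses the closure of its $s'$-disc. It is then a geodesic, and the tests force $w_1=\dots=w_n$. So $\dim\mathcal N_s=1$ at a point of $\mathcal K$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thmDyn}]
Let $\mathcal G(s,k)$ be the set of $\tau\in\Theta_s$ for which $\dim\mathcal N_s<k$ almost everywhere. The measure of $\{\dim\mathcal N_s\ge k\}$ in the unit tangent bundle is upper semicontinuous in $\tau$, so $\mathcal G(s,k)$ is a $G_\delta$ set. We show by descending induction on $k\ge2$ that it is dense for every $s$.

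The case $k=n+1$ is trivial. Assume the result for $k+1$. For $s'<s$ and $\tau\in\mathcal G(s',k+1)\cap\Theta_{s'}^+$, we have $\dim\mathcal N\le\dim\mathcal N_{s'}\le k$ almost everywhere. Proposition~\ref{null} gives $\tau\in\mathcal G(s,k)$. These profiles are dense in $\Theta_{s'}$, and $\bigcup_{s'<s}\Theta_{s'}$ is dense in $\Theta_s$. This completes the induction.

For $\tau$ in the residual set $\mathcal G(1,2)\cap\Theta_1^+$, we get $\dim\mathcal N=1$ almost everywhere. Theorem~\ref{thmDyn} is proved, and with it Theorem~\ref{main}.
\end{proof}

\section{Application to eigenfunctions}

The quantum ergodicity theorem~\cite{CdV} applies to every closed Riemannian manifold with ergodic geodesic flow. Theorem~\ref{main} shows that this hypothesis puts no restriction on the topology.

\begin{cor}
Every closed connected manifold of dimension at least two has a smooth metric such that, in any orthonormal basis of Laplace eigenfunctions, a subsequence of density one equidistributes in the unit cotangent bundle.
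\end{cor}

\end{document}
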